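\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathbf{Id}}
\newcommand{\id}{\mathbf{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\adj}{\operatorname{adj}}

\title{A short derivation of linearized Griffith energies\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Friedrich's theorem that frame indifferent Griffith energies are compact modulo piecewise rigid motions in the small strain limit, and $\Gamma$-converge to a linearized Griffith functional. The original proof rests on a quantitative rigidity estimate in $SBD$ and is confined to the plane. The present one needs no such estimate and works in every dimension. We transport the displacement, with signed multiplicities, to the configuration halfway between the reference body and the deformed one. There the constraint $\nabla y\in SO(d)$ becomes linear.
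\end{abstract}

\tableofcontents

\section{Introduction}

In the variational theory of brittle fracture \cite{FM} a deformation pays for its elastic energy and for the area of its cracks. When strains are small one expects that the frame indifferent elastic energy may be replaced by its linearization. For uncracked bodies this was justified by Dal Maso, Negri and Percivale \cite{DNP} by means of the rigidity estimate of Friesecke, James and M\"uller \cite{FJM}. That estimate is not directly available for a cracked body, which has no regularity and may fall into many pieces.

Negri and Toader \cite{NT} treated a restricted class of cracks. For arbitrary cracks in the plane the problem was solved by Friedrich \cite{F17}. He showed that sequences of bounded energy are described in the limit by a partition of the body, a rigid motion of each piece and a displacement field, and he identified the $\Gamma$-limit. His proof starts from the $SBD$-rigidity estimate of Friedrich and Schmidt \cite{FS}, itself the subject of a long paper, in which deformation and crack are modified on many scales. The modification errors must then be removed by a further iterative construction. Later works avoid this estimate by changing the model: they penalize the second gradient \cite{F20,FSS} or the curvature of the free surface \cite{FKZ}. We know of no other proof for the original model, and of none in dimension $d\ge3$.

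In this article we prove the compactness and $\Gamma$-convergence theorems of \cite{F17} for the original model and all $d\ge2$. We use neither \cite{FS} nor \cite{FJM}, and no compactness theorem in $GSBD$. Apart from basic facts on $BV$ and $GSBD$ functions, we quote three results which are background material in \cite{F17} as well: Ambrosio's compactness theorem in $SBV$ (here with the weak continuity of determinants), the qualitative Liouville theorem of \cite{CGP}, and, for recovery sequences only, the density theorem of \cite{Iur}. The applications to loads and cleavage laws in \cite{F17} are not revisited.

The first essential point is a change of variables. If $\nabla y$ is a rotation, then the gradient of the displacement $y-\id$ with respect to the \emph{midpoint} $z=\frac12(\id+y)$ is a Cayley transform, and hence exactly skew. In the variable $z$ the nonlinear energy therefore controls the linear strain, without a quadratic remainder. The map $z$ need not be injective, but this does no harm if one sums over preimages with signs. All that is needed is the Piola identity for $z$, and it fails by at most a multiple of the crack area (Lemma \ref{lem:piola}). Compactness then follows from a criterion of Fr\'echet--Kolmogorov type (Lemma \ref{lem:FK}).

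The second essential point is the constant in front of the crack area, which has to be $1$. We obtain it by averaging over balls whose radius is the typical strain $\sqrt\eps$. On this scale the elastic energy is negligible and the deformation looks piecewise rigid, so that the divergence theorem gives the sharp bound (Lemma \ref{lem:sharp}). The outcome is a single inequality, \eqref{eq:master}, which yields the regularity of the limit, its strain and the surface estimate.

Several ingredients are borrowed. That the difference of two isometric configurations is an infinitesimal flex of their average is classical for surfaces and frameworks \cite{Pog,CW}, and the same rotation of a graph appears in \cite{Minty}. Lemma \ref{lem:piola}(i) is a relative of the curl estimate in \cite{CGP}. It is proved by interpolation on a random grid as in \cite{Ch}, and the defect in the Piola identity serves as a measure of fracture in \cite{HM}. Lemma \ref{lem:FK} adapts the simplex argument of \cite{Kohn,CCF} and the compactness proof of Chambolle and Crismale \cite{CC}. Lemma \ref{lem:chain} is a directional form of the chain rule criterion of \cite{A95,AM}. What we believe to be new is the use of the midpoint map for cracked bodies, together with Lemma \ref{lem:sharp}.

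The paper is organized as follows. Section \ref{sec:main} states the results and Section \ref{sec:pre} collects the background. Compactness is proved in Section \ref{sec:comp}. The short Sections \ref{sec:coarse} and \ref{sec:gamma} deal with the coarsest partition and the $\Gamma$-limit.

\section{The model and main results}\label{sec:main}

\subsection{The nonlinear model}

Throughout, $d\ge2$, $\Omega\subset\R^d$ is a bounded open set with Lipschitz boundary, and $M>0$ is fixed. Put
\[
SBV_M(\Omega)=\{y\in SBV(\Omega,\R^d):\ \|y\|_\infty+\|\nabla y\|_\infty\le M,\ \Hd(J_y)<\infty\}.
\]
The density $W:\R^{d\times d}\to[0,\infty)$ is continuous, frame indifferent, of class $C^3$ near $SO(d)$ and zero on $SO(d)$. Moreover $W(F)\ge c\dist^2(F,SO(d))$ for $|F|\le M$, with $c>0$. The energy is
\[
E_\eps(y)=\frac1\eps\int_\Omega W(\nabla y)+\Hd(J_y),\qquad y\in SBV_M(\Omega).
\]
We write $e(F)=\frac12(F+F^T)$ for the linear strain, $\gamma(F)=\frac12(F^TF-\Id)$ for the nonlinear strain, and $Q$ for the nonnegative quadratic form $D^2W(\Id)$. By frame indifference and Taylor's formula,
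\begin{equation}\label{eq:taylor}
\eps^{-1}W(\Id+\sqrt\eps H)=\tfrac12Q(e(H))+O(\eps^{1/8})\qquad\text{if } |H|\le c\eps^{-1/8}.
\end{equation}
We fix a sequence $\eps_k\to0$ and set $\delta_k=\sqrt{\eps_k}$.

\subsection{Compactness and limiting configurations}

Let $\cP=(P_j)_j$ be a Caccioppoli partition of $\Omega$ and $\partial\cP=\Omega\cap\bigcup_j\partial^*P_j$. By $\mathcal R(\cP)$ we denote the maps $\sum_j(R_jx+b_j)\chi_{P_j}$ with $R_j\in SO(d)$ and $b_j\in\R^d$. The set $\mathcal A(\cP)$ is defined in the same way with skew matrices in place of rotations. We consider triples $(u,\cP,T)$ with $T\in\mathcal R(\cP)$. Such a triple belongs to $\mathcal D$ if $u\in SBV(\Omega,\R^d)$, and to $\mathcal D_\infty$ if $v=\nabla T^Tu\in GSBD^2(\Omega)$. In the second case $e(\nabla T^T\nabla u)$ stands for $e(\nabla v)$.

For $d=2$, assertions \eqref{eq:c1}--\eqref{eq:c4} below are the compactness theorem of \cite{F17}.

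\begin{theorem}\label{th:comp}
Let $y_k\in SBV_M(\Omega)$ with $\sup_kE_{\eps_k}(y_k)<\infty$. Along a subsequence there are $(u_k,\cP_k,T_k)\in\mathcal D$ with $\cP_k=(P^k_j)_j$, a triple $(u,\cP,T)\in\mathcal D_\infty$ and $c>0$ such that
\begin{align}
&u_k-\delta_k^{-1}(y_k-T_k)\to0\ \text{ a.e.},\qquad \|\nabla u_k\|_\infty\le c\eps_k^{-1/8},\label{eq:c1}\\
&|P_j^k\triangle P_j|\to0\ \text{ for all } j,\qquad T_k\to T\ \text{ and }\ \nabla T_k\to\nabla T\ \text{ in } L^2,\label{eq:c2}\\
&u_k\to u\ \text{ a.e.},\qquad e(\nabla T_k^T\nabla u_k)\rightharpoonup e(\nabla T^T\nabla u)\ \text{ in } L^2,\label{eq:c3}\\
&\frac1{\eps_k}\int_\Omega W(\nabla y_k)+o(1)\ge\frac1{\eps_k}\int_\Omega W(\Id+\delta_k\nabla T_k^T\nabla u_k),\label{eq:c4a}\\
&\liminf_{k\to\infty}\Hd(J_{y_k})\ge\Hd(\partial\cP)+\Hd(J_u\setminus\partial\cP).\label{eq:c4}
\end{align}
In addition, $\delta_k^{-1}\gamma(\nabla y_k)\rightharpoonup e(\nabla T^T\nabla u)$ in $L^2$, one can take $\cP_k=\cP$, and the rigid motions $R^k_jx+b^k_j$ which make up $T_k$ can be chosen to satisfy
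\begin{equation}\label{eq:sep}
\delta_k^{-1}\big(|R^k_i-R^k_j|+|b^k_i-b^k_j|\big)\to\infty\qquad\text{for } i\ne j \text{ with } |P_i|,|P_j|>0.
\end{equation}
\end{theorem}

\begin{definition}[\cite{F17}]
We write $y_k\to(u,\cP,T)$, and call $(u,\cP,T)\in\mathcal D_\infty$ a \emph{limiting triple}, if \eqref{eq:c1}--\eqref{eq:c4} hold for some $(u_k,\cP_k,T_k)\in\mathcal D$. A partition $\cP$ is \emph{admissible} if it occurs in a limiting triple. It is \emph{coarsest} if, in addition, \eqref{eq:sep} holds for every choice of the limiting triple with partition $\cP$ and of the corresponding $(u_k,\cP_k,T_k)$.
\end{definition}

\begin{theorem}\label{th:coarse}
Let $(y_k)_k$ and $(u,\cP,T)$ be the subsequence and the triple of Theorem \ref{th:comp}, with \eqref{eq:sep}. Then every limiting triple has third component $T$, and $\cP$ is the unique coarsest partition. Moreover, $y_k\to(u',\cP,T)$ if and only if $u'\in u+\nabla T\mathcal A(\cP)$.
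\end{theorem}

\subsection{The limiting linearized model and $\Gamma$-convergence}

On $\mathcal D_\infty$ define
\[
E(u,\cP,T)=\int_\Omega\frac12Q(e(\nabla T^T\nabla u))+\Hd(J_u\setminus\partial\cP)+\Hd(\partial\cP).
\]

\begin{theorem}\label{th:gamma}
Let $(u,\cP,T)\in\mathcal D_\infty$.
\begin{itemize}
\item[(i)] If $y_k\in SBV_M(\Omega)$ and $y_k\to(u,\cP,T)$, then $\liminf_kE_{\eps_k}(y_k)\ge E(u,\cP,T)$.
\item[(ii)] If $u\in L^2$ and $\|T\|_\infty+\|\nabla T\|_\infty<M$, there are $y_k\in SBV_M(\Omega)$ such that $y_k\to(u,\cP,T)$ and $E_{\eps_k}(y_k)\to E(u,\cP,T)$.
\end{itemize}
\end{theorem}

\begin{rem}
The condition on $T$ in (ii) is not displayed in the statement in \cite{F17}, but it enters the proof there as the requirement that $M$ be large enough. It cannot be omitted, since every limiting triple has $T\in SBV_M(\Omega)$.
\end{rem}

\section{Preliminaries}\label{sec:pre}

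\subsection{$SBV$ and $GSBD$ functions}

Our reference for $BV$ functions is \cite{AFP}. Inclusions between jump sets or boundaries are meant up to $\Hd$-null sets. The following is contained in \cite[Theorems 4.7 and 4.8, Corollary 5.31]{AFP}.

\begin{theorem}\label{th:amb}
Let $U$ be a bounded open set and let $f_n\in SBV(U,\R^l)$ be such that $\|f_n\|_\infty+\|\nabla f_n\|_\infty+\Hd(J_{f_n})$ is bounded. Then a subsequence converges in $L^1$ to some $f\in SBV(U,\R^l)$. The gradients and their minors converge weakly$^*$ in $L^\infty$ to those of $f$, and $\int_{J_f}\psi\,d\Hd\le\liminf_n\int_{J_{f_n}}\psi\,d\Hd$ for every bounded continuous $\psi\ge0$.
\end{theorem}

Let $f\in SBV(U,\R^d)$ have bounded gradient. We always count preimages under $f$ within the set of full measure on which $f$ is approximately differentiable. For bounded measurable $g$ put
\[
f_\#g(p)=\sum_{x\in f^{-1}(p)}g(x)\operatorname{sgn}\det\nabla f(x),\qquad N_f(p)=\#f^{-1}(p).
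\]
By the area formula \cite[3.1.8, 3.2.5]{Fed}, for bounded Borel functions $\phi$,
\begin{equation}\label{eq:area}
\int_{\R^d}\phi\,f_\#g=\int_Ug\,\phi(f)\det\nabla f,\qquad\int_{\R^d}\phi\,N_f=\int_U\phi(f)\,|\det\nabla f|.
\end{equation}

Next we recall some facts from \cite[Sections 3, 4, 6, 8 and 9]{DM}. A measurable $v:\Omega\to\R^d$ lies in $GBD(\Omega)$ if one finite measure bounds $|D_\xi\tau(v\cdot\xi)|$ for all $\xi\in S^{d-1}$ and all $\tau\in C^1(\R)$ with $|\tau|\le\frac12$ and $0\le\tau'\le1$. In that case, for each $\xi$ and a.e.\ $s\in\xi^\perp$, the slice $v_s(t)=v(s+t\xi)\cdot\xi$ is locally $BV$, with approximate derivative $\xi\cdot e(\nabla v)\xi$. The set $J_v$ is countably rectifiable, with normal $\nu_v$. The jumps of $v_s$ are the points of $J_v$ on the line at which $v^+\cdot\xi\ne v^-\cdot\xi$, and these two numbers are its one-sided limits. The vector space $GSBD^2(\Omega)$ consists of those $v$ whose slices have no Cantor part and which satisfy $e(\nabla v)\in L^2$ and $\Hd(J_v)<\infty$.

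Let $\mathcal T$ be the set of $\tau\in C^1(\R,[0,1])$ with bounded derivative.

\begin{lemma}\label{lem:chain}
Let $v:\Omega\to\R^d$ be measurable, $S\in L^2(\Omega,\R^{d\times d}_{\rm sym})$, and let $\mu$ be a finite measure. Suppose that
\[
\big|D_\xi\tau(v\cdot\xi)-\tau'(v\cdot\xi)\,(\xi\cdot S\xi)\,\mathcal L^d\big|\le\mu\qquad\text{for all }\xi\in S^{d-1},\ \tau\in\mathcal T.
\]
Then $v\in GSBD^2(\Omega)$, $e(\nabla v)=S$ and $\Hd\lfloor J_v\le\mu$.
\end{lemma}

\begin{proof}
By definition $v\in GBD(\Omega)$. Fix $\xi$, and let $\lambda_s$ be the diffuse part of $Dv_s$ minus $(\xi\cdot S\xi)(s+t\xi)\,dt$. Slicing the hypothesis and using the chain rule in one variable, we get
\[
\int_{\xi^\perp}\int|\tau'(v_s)|\,d|\lambda_s|\,ds\le\mu(\Omega),\qquad
|\tau(v^+\cdot\xi)-\tau(v^-\cdot\xi)|\,|\nu_v\cdot\xi|\,\Hd\lfloor J_v\le\mu .
\]
Add the first inequality for $\tau=\frac12(1+\sin nt)$ and $\tau=\frac12(1+\cos nt)$, and let $n\to\infty$. This gives $\lambda_s=0$ for a.e.\ $s$, so there is no Cantor part and $e(\nabla v)=S$. In the second inequality let $\xi$ run through a countable dense set and take $\tau=\frac12(1+\sin(\alpha t+\beta))$ with rational $\alpha,\beta$. The supremum of the densities is $1$ on $J_v$, whence $\Hd\lfloor J_v\le\mu$.
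\end{proof}

\begin{theorem}[\cite{Iur}]\label{th:dens}
For $v\in GSBD^2(\Omega)\cap L^2$ there are $v_n\in SBV(\Omega,\R^d)$ with $v_n,\nabla v_n\in L^\infty$ such that $v_n\to v$ and $e(\nabla v_n)\to e(\nabla v)$ in $L^2$, and $\Hd(J_{v_n}\triangle J_v)\to0$.
\end{theorem}

\subsection{Caccioppoli partitions}

A countable partition $\cP=(P_j)_j$ of $\Omega$ is a Caccioppoli partition if $\sum_j\Hd(\Omega\cap\partial^*P_j)<\infty$. Its components can always be ordered by decreasing measure. By \cite[Theorem 4.17]{AFP}, $\Hd$-a.e.\ point of $\Omega$ is a density point of one component or lies on the essential boundary of exactly two. In particular, a bounded function which is constant on each $P_j$ is in $SBV$ and jumps only on $\partial\cP$. Also, $J_u\cup\partial\cP=J_v\cup\partial\cP$ if $v=\nabla T^Tu$ with $T\in\mathcal R(\cP)$.

\subsection{Piecewise rigidity}

\begin{theorem}[\cite{CGP}]\label{th:cgp}
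Let $U$ be a bounded Lipschitz set. If $y\in SBV(U,\R^d)$, $\Hd(J_y)<\infty$ and $\nabla y\in SO(d)$ a.e., then $y\in\mathcal R(\cP)$ for a Caccioppoli partition $\cP$ of $U$ with $\partial\cP\subset J_y$.
\end{theorem}

\begin{corollary}\label{cor:cgp}
If in Theorem \ref{th:amb} the set $U$ is Lipschitz, $l=d$ and $\dist(\nabla f_n,SO(d))\to0$ in $L^2$, then $f$ is as in Theorem \ref{th:cgp} and $\nabla f_n\to\nabla f$ in $L^2$.
\end{corollary}

\begin{proof}
By weak convergence, $|\nabla f|^2\le d$ and $\det\nabla f=1$ a.e. The inequality of arithmetic and geometric means for the singular values forces $\nabla f\in SO(d)$. Hence the $L^2$ norms of the gradients converge, and the convergence is strong.
\end{proof}

\section{Compactness of rescaled configurations}\label{sec:comp}

\subsection{Preparations}

Let $\adj F$ be the adjugate matrix, so that $F\adj F=(\det F)\Id$. For $\xi\in S^{d-1}$ put
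\[
\sigma_\xi(F)=\adj\big(\tfrac12(\Id+F)\big)\,\xi,\qquad q_\xi(F)=\xi\cdot(F-\Id)\,\sigma_\xi(F).
\]
If $F=\nabla y$ and $z=\frac12(\id+y)$, then $\sigma_\xi(F)$ is a direction in which $z$ moves parallel to $\xi$, and $q_\xi(F)$ is the derivative of $(y-\id)\cdot\xi$ in that direction.

\begin{lemma}\label{lem:alg}
For $R\in SO(d)$ we have $|\sigma_\xi(R)|\le1$ and $q_\xi(R)=0$. For $|F|\le M$,
\[
|q_\xi(F)|+|\gamma(F)|\le C\dist(F,SO(d)),\qquad|q_\xi(F)-\xi\cdot\gamma(F)\xi|\le C|F-\Id|\dist(F,SO(d)).
\]
\end{lemma}

\begin{proof}
Let $\sigma=\sigma_\xi(R)$. The singular values of $\frac12(\Id+R)$ are at most $1$, so $|\sigma|\le1$. Next, $(R+\Id)\sigma\cdot(R-\Id)\sigma=|R\sigma|^2-|\sigma|^2=0$. If $\Id+R$ is invertible, then $(R+\Id)\sigma$ is a nonzero multiple of $\xi$, and so $q_\xi(R)=0$. Such $R$ are dense in $SO(d)$. Thus the polynomials $q_\xi$ and $\gamma$ vanish on $SO(d)$, which gives the first estimate. The polynomial $q_\xi-\xi\cdot\gamma\xi$ also has zero derivative at $\Id$. For the second estimate apply the mean value theorem to it between $F$ and a nearest rotation $R$, noting that $|R-\Id|\le2|F-\Id|$.
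\end{proof}

For smooth $f$ the field $(\adj\nabla f)\xi$ is divergence free. The next lemma bounds the defect caused by cracks.

\begin{lemma}\label{lem:piola}
Let $U$ be a bounded open set, $f\in SBV(U,\R^d)$ and $g\in SBV(U)$, with $g,\nabla g,\nabla f\in L^\infty$ and $m=\Hd(J_f\cup J_g)<\infty$. Let $\xi\in S^{d-1}$, $\sigma=(\adj\nabla f)\xi$ and $C_f=C(d)\|\nabla f\|_\infty^{d-1}$.
\begin{itemize}
\item[(i)] If $g$ has compact support in $U$, then $\big|\int_U\nabla g\cdot\sigma\big|\le C_f\|g\|_\infty\,m$.
\item[(ii)] If $\phi\in C^1_c(\R^d)$ and $g\,\phi(f)$ has compact support in $U$, then
\[
\Big|\int_{\R^d}\partial_\xi\phi\;f_\#g\Big|\le\|\phi\|_\infty\Big(\int_U|\nabla g\cdot\sigma|+C_f\|g\|_\infty\,m\Big).
\]
\item[(iii)] If $g$ has compact support in $U$, then $\big|\int_U\nabla g\cdot\sigma\big|\le C_f\|\nabla g\|_\infty\,m^{d/(d-1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
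(i) By homogeneity let $\|\nabla f\|_\infty\le1$. For small $h>0$ and $\theta\in(0,1)^d$, divide the cubes of the grid $h(\theta+\mathbb Z^d)$ into the $d!$ standard simplices, each of which has an edge parallel to each coordinate axis. The simplices meeting the support of $g$ lie in $U$. Call such a simplex \emph{bad} if one of its edges meets $J_f\cup J_g$, and \emph{good} otherwise. For a vector $\zeta$, the points $x$ such that $[x,x+\zeta]$ meets $J_f\cup J_g$ form a set of measure at most $|\zeta|m$. So the number of bad simplices, averaged over $\theta$, is at most $Ch^{1-d}m$, and their average total volume is $O(h)$.

Let $f_h,g_h$ be the piecewise affine interpolants and $U_h$ the union of the good simplices. By slicing \cite[Section 3.11]{AFP}, for a.e.\ $\theta$ the $i$-th partial derivative of $(f_h,g_h)$ on a good simplex is the mean of that of $(f,g)$ over the edge parallel to $\mathbf e_i$. Hence $|\nabla f_h|\le C$ and $|\nabla g_h|\le C\|\nabla g\|_\infty$ on $U_h$. Since translations are continuous in $L^1$, the average over $\theta$ of $\int_{U_h}|\nabla(f_h,g_h)-\nabla(f,g)|$ tends to $0$ with $h$. Therefore the average of
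\[
\int_{U_h}\nabla g_h\cdot(\adj\nabla f_h)\xi
\]
converges to $\int_U\nabla g\cdot\sigma$. Now integrate by parts on each simplex. The normal component of $(\adj\nabla f_h)\xi$ on a face involves only tangential derivatives of $f_h$, so the faces between good simplices cancel. On the other faces of $U_h$ either $g_h=0$, or the neighbor is bad and the contribution is at most $C\|g\|_\infty h^{d-1}$. This proves (i).

(ii) Apply (i) to $g\,\phi(f)$, and use \eqref{eq:area} and
\[
\nabla(g\,\phi(f))\cdot\sigma=\phi(f)\,\nabla g\cdot\sigma+g\,\partial_\xi\phi(f)\det\nabla f.
\]

(iii) After scaling $f$ and $g$ and rotating the values of $f$, we may assume that $|\nabla f|,|\nabla g|\le1$ and $\xi=\mathbf e_1$. With $\Phi=(g,f_2,\dots,f_d)$ we have $\nabla g\cdot\sigma=\det\nabla\Phi$. So the integral in question equals $\int_{\R^d}n$, where $n=\Phi_\#1$ is integrable and integer valued. If $\phi$ is supported in one of the half-spaces $\Pi^\pm=\{\pm p_1>0\}$, then $\phi(\Phi)$ has compact support in $U$. Thus (ii), applied to the pair $(\Phi,1)$, gives $|Dn|(\Pi^\pm)\le Cm$. The Sobolev inequality in $\Pi^\pm$ yields $\int|n|\le\int|n|^{d/(d-1)}\le Cm^{d/(d-1)}$.
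\end{proof}

We now make the constant in (i) sharp. Let $B$ be the unit ball, fix $\psi\in C^1_c(B)$ with $\psi\ge0$ and $\int\psi=1$, and put $\psi_r=r^{-d}\psi(\cdot/r)$.

\begin{lemma}\label{lem:sharp}
Let $y_k\in SBV(\Omega,\R^d)\cap L^\infty$ and $g_k\in SBV(\Omega)$ satisfy $J_{g_k}\subset J_{y_k}$, $|g_k|\le\frac12$ and
\[
\|\nabla y_k\|_\infty+\delta_k\|\nabla g_k\|_\infty+\delta_k^{-1}\|\dist(\nabla y_k,SO(d))\|_{L^2}+\Hd(J_{y_k})\le C_0 .
\]
Suppose that $\Hd\lfloor J_{y_k}$ converges weakly$^*$ in $\Omega$ to $\mu$. Then for $\phi\in C^1_c(\Omega)$ and $\phi_k=\phi*\psi_{\delta_k}$,
\[
\limsup_{k\to\infty}\Big|\int_\Omega\nabla(\phi_kg_k)\cdot\sigma_\xi(\nabla y_k)\Big|\le\int_\Omega|\phi|\,d\mu .
\]
\end{lemma}

\begin{proof}
\emph{Step I: the unit ball.} We claim that for every $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{eq:unit}
\Big|\int_B\nabla(\psi g)\cdot\sigma_\xi(\nabla y)\Big|\le\int_{J_y\cup J_g}(\psi+\eta)\,d\Hd+C_\eta\int_B\dist^2(\nabla y,SO(d))
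\end{equation}
for all bounded $SBV$ functions $y,g$ on $B$ with $|\nabla y|,|\nabla g|\le C_0$ and $|g|\le\frac12$.

Suppose that $(y_n,g_n)$ violates \eqref{eq:unit} with $C_\eta=n$. Let $I_n$ be the left-hand side, $J_n=J_{y_n}\cup J_{g_n}$ and $m_n=\Hd(J_n)$. As $I_n$ is bounded, so is $m_n$, and $\dist(\nabla y_n,SO(d))\to0$ in $L^2$. Lemma \ref{lem:piola}(iii) gives $\eta m_n<I_n\le Cm_n^{d/(d-1)}$. Hence $m_n\ge m_*$ for some $m_*>0$.

We make the $y_n$ uniformly bounded by a standard use of the coarea formula, as in \cite[Theorem 2.3]{F18}. Given $\lambda>0$ and a component $f$ of $y_n$, there is $t\in(0,\lambda)$ such that
\[
\sum\nolimits_{i\in\mathbb Z}\Hd\big(B\cap\partial^*\{f>t+i\lambda\}\setminus J_f\big)\le\lambda^{-1}\int_B|\nabla f| .
\]
Replace $f$ by $f-\lambda\lfloor(f-t)/\lambda\rfloor$. This leaves $\nabla y_n$ unchanged and adds jumps of measure at most $C/\lambda$. By Theorem \ref{th:amb} and Corollary \ref{cor:cgp}, a subsequence of the modified pairs converges to some $(y,g)$. Here $y$ is piecewise rigid, $\nabla y_n\to\nabla y$ strongly and $\nabla g_n\rightharpoonup\nabla g$ weakly in $L^2$.

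The field $\sigma=\sigma_\xi(\nabla y)$ is piecewise constant and jumps only on $J_y$. By Lemma \ref{lem:alg} we have $|g\sigma|\le\frac12$, so the jumps of $g\sigma$ have size at most $1$. The distributional divergence of the compactly supported $SBV$ field $\psi g\sigma$ has integral zero. Therefore
\[
\lim_nI_n=\Big|\int_B\nabla(\psi g)\cdot\sigma\Big|\le\int_{J_y\cup J_g}\psi\,d\Hd\le\liminf_n\int_{J_n}\psi\,d\Hd+\frac C\lambda\le\lim_nI_n-\eta m_*+\frac C\lambda .
\]
For large $\lambda$ this is a contradiction.

\emph{Step II: averaging.} Let $r=\delta_k$ and $x_0\in\operatorname{supp}\phi$. For large $k$ we may apply \eqref{eq:unit} to $r^{-1}y_k(x_0+r\,\cdot)$ and $g_k(x_0+r\,\cdot)$. Change variables back, divide by $r$, multiply by $|\phi(x_0)|$ and integrate over $x_0$. The result is
\begin{align*}
\Big|\int_\Omega\nabla(\phi_kg_k)\cdot\sigma_\xi(\nabla y_k)\Big|\le{}&\int_{J_{y_k}}|\phi|*\psi_r\,d\Hd\\
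&+|B|\,\|\phi\|_\infty\Big(\eta\,\Hd(J_{y_k})+\frac{C_\eta}r\int_\Omega\dist^2(\nabla y_k,SO(d))\Big).
\end{align*}
The last integral is $O(r^2)$. Let $k\to\infty$ and then $\eta\to0$.
\end{proof}

The next lemma produces the partition. We write $\langle p\rangle=\min\{|p|,1\}$. The space $\R^d\cup\{\infty\}$ carries the chordal metric, in which finite points $p,p'$ have distance at most $2\langle p-p'\rangle$. An \emph{infinitesimal rigid motion} is an affine map with skew gradient.

\begin{lemma}\label{lem:FK}
Let $w_k:\Omega\to\R^d$ be measurable, let $\omega_k\to0$, and suppose that for all $h\in\R^d\setminus\{0\}$
\begin{equation}\label{eq:FK}
\int_{\Omega\cap(\Omega-h)}\Big\langle\big(w_k(x+h)-w_k(x)\big)\cdot\frac h{|h|}\Big\rangle\,dx\le C|h|+\omega_k .
\end{equation}
Then, along a subsequence, there are a countable partition $(\bar P_j)_j$ of $\Omega$ into sets of positive measure, infinitesimal rigid motions $a^k_j$ and a measurable $v:\Omega\to\R^d$ such that, for every $j$,
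\[
w_k-a^k_j\to v\ \text{ a.e.\ in }\bar P_j,\qquad w_k-a^k_j\to\infty\ \text{ a.e.\ in }\Omega\setminus\bar P_j .
\]
\end{lemma}

\begin{proof}
\emph{Step I: one cube.} Let $w$ be measurable on a cube $K$, and put
\[
D(x,x')=\Big\langle(w(x)-w(x'))\cdot\frac{x-x'}{|x-x'|}\Big\rangle,\qquad\Delta=\frac1{|K|^2}\int_K\int_KD .
\]
We claim that $\int_K\langle w-a\rangle\le C|K|\Delta$ for some infinitesimal rigid motion $a$. By scaling, let $K$ be the unit cube. Fix small balls $B_0,\dots,B_d\subset K$ such that the simplices with one vertex in each ball are uniformly nondegenerate. By averaging there are $x_i\in B_i$ with
\[
\sum\nolimits_{i<j}D(x_i,x_j)+\sum\nolimits_i\int_KD(x,x_i)\,dx\le C_1\Delta .
\]
If $C_1\Delta\ge1$, take $a=0$. Otherwise the affine map $\ell$ with $\ell(x_i)=w(x_i)$ satisfies $|(x_i-x_j)\cdot e(\nabla\ell)(x_i-x_j)|\le C\Delta$, so $|e(\nabla\ell)|\le C\Delta$ by polarization. Then $a(x)=\ell(x)-e(\nabla\ell)x$ satisfies $|a(x_i)-w(x_i)|\le C\Delta$. Since $(a(x)-a(x_i))\cdot(x-x_i)=0$, we obtain
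\[
\big\langle(w-a)(x)\cdot(x-x_i)\big\rangle\le C\big(D(x,x_i)+\Delta\big),\qquad i=0,\dots,d.
\]
Taking differences controls the products of $(w-a)(x)$ with the basis $x_i-x_0$. Integration gives the claim.

\emph{Step II: the partition.} For each dyadic cube $K\subset\Omega$ let $a^K_k$ be the motion given by Step I for $w_k$. Let $\Omega^{(n)}$ be the union of these cubes of side $2^{-n}$, and let $a_{k,n}=a^K_k$ on each of them. Summing over the cubes and using \eqref{eq:FK} for $|h|\le\sqrt d\,2^{-n}$, we find
\begin{equation}\label{eq:approx}
\limsup_{k\to\infty}\int_{\Omega^{(n)}}\langle w_k-a_{k,n}\rangle\le C2^{-n},\qquad\text{while }\ |\Omega\setminus\Omega^{(n)}|\to0 .
\end{equation}
Pass to a subsequence such that, for each pair $K,K'$, the maps $a^K_k-a^{K'}_k$ either converge or tend to $\infty$ a.e. This is possible because a nonzero affine map vanishes only on a null set.

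Fix $K$. For each $n$ the sequence $(a_{k,n}-a^K_k)_k$ converges a.e.\ on $\Omega^{(n)}$ in $\R^d\cup\{\infty\}$. By \eqref{eq:approx}, $(w_k-a^K_k)_k$ is therefore Cauchy in measure for the chordal metric. After a further extraction it converges a.e., for every $K$. Let $P^K$ be the set on which the limit is finite. By the above alternative, two such sets are equal or disjoint up to null sets. On $Z=\Omega\setminus\bigcup_KP^K$ we have $w_k-a_{k,n}\to\infty$ a.e.\ in $\Omega^{(n)}$, so $|Z|=0$ by \eqref{eq:approx}. Let the $\bar P_j$ be the distinct sets $P^K$ of positive measure, and choose one cube $K$ for each of them.
\end{proof}

Finally, the auxiliary fields $u_k$ in Theorem \ref{th:comp} are easy to supply once the behavior of $y_k$ itself is known.

\begin{lemma}\label{lem:rep}
Let $y_k\in SBV_M(\Omega)$, $(u,\cP,T)\in\mathcal D_\infty$ and $v=\nabla T^Tu$. Suppose that for each $j$ there are rigid motions $T^k_j$ converging to the rigid motion $T_j$ of $T$ on $P_j$, with $\delta_k^{-1}(y_k-T^k_j)\to u$ a.e.\ in $P_j$. Suppose also that \eqref{eq:c4} holds and that
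\begin{equation}\label{eq:el}
\liminf_{k\to\infty}\frac1{\eps_k}\int_\Omega W(\nabla y_k)\ge\int_\Omega\frac12Q(e(\nabla v)).
\end{equation}
Then $y_k\to(u,\cP,T)$, with $\cP_k=\cP$ and, for each $j$, with $T_k=T^k_j$ on $P_j$ for large $k$.
\end{lemma}

\begin{proof}
Replace $T^k_j$ by $T_j$ whenever $\sup_\Omega|T^k_j-T_j|>1$. Then $T_k=\sum_jT^k_j\chi_{P_j}$ satisfies \eqref{eq:c2} by dominated convergence. Choose functions $s_n\to v$ a.e.\ and $H_n\to e(\nabla v)$ in $L^2$ which are constant on the cubes of a grid. Refine the grid until $v_n(x)=s_n(x)+H_n(x)(x-x_K)$, where $x_K$ is the center of the cube containing $x$, satisfies $|v_n-s_n|\le1/n$. Let $n(k)\to\infty$ so slowly that $\|H_{n(k)}\|_\infty\le c\eps_k^{-1/8}$, and put $u_k=\nabla T_k\,v_{n(k)}\in SBV(\Omega,\R^d)$. Since $\nabla T_k^T\nabla u_k=H_{n(k)}$, we have \eqref{eq:c1} and \eqref{eq:c3}. By \eqref{eq:taylor} the right-hand side of \eqref{eq:c4a} tends to that of \eqref{eq:el}, so \eqref{eq:c4a} holds as well.
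\end{proof}

\subsection{Proof of Theorem \ref{th:comp}}

We pass to subsequences without relabeling. In the first part we construct the partition and the rigid motions.

\begin{proof}[Proof of Theorem \ref{th:comp}, part 1]
\emph{Step I: reduction to the identity.} The energy bound gives $\|\dist(\nabla y_k,SO(d))\|_{L^2}\le C\delta_k$. By Lemma \ref{lem:alg} we may assume
\[
\gamma_k:=\delta_k^{-1}\gamma(\nabla y_k)\rightharpoonup S\quad\text{in } L^2 .
\]
By Corollary \ref{cor:cgp}, $y_k\to T$ in $L^1$ and $\nabla y_k\to\nabla T$ in $L^2$, where $T=\sum_iL_i\chi_{\Omega_i}$. Here $(\Omega_i)_i$ is a Caccioppoli partition with boundaries in $J_T$, and the rigid motions $L_i$ may be taken distinct. Put
\[
\bar y_k=\sum\nolimits_i\chi_{\Omega_i}\,L_i^{-1}\circ y_k=\id+\nabla T^T(y_k-T).
\]
These maps are uniformly bounded $SBV$ functions with $J_{\bar y_k}\subset J_{y_k}\cup J_T$. Their gradients differ from $\nabla y_k$ by a rotation, so the strain $\gamma_k$ and the distance to $SO(d)$ are unchanged. Moreover $\bar y_k\to\id$ and $\nabla\bar y_k\to\Id$ in $L^2$. Let $\mu_0$ and $\mu$ be weak$^*$ limits in $\Omega$ of $\Hd\lfloor J_{y_k}$ and $\Hd\lfloor J_{\bar y_k}$. Using Theorem \ref{th:amb} for the first inequality, we have
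\begin{equation}\label{eq:mu}
\Hd\lfloor J_T\le\mu_0,\qquad\mu\le\mu_0+\Hd\lfloor J_T .
\end{equation}

\emph{Step II: passage to the midpoint configuration.} Let
\[
z_k=\tfrac12(\id+\bar y_k),\qquad\bar u_k=\delta_k^{-1}(\bar y_k-\id),\qquad\sigma_k=\sigma_\xi(\nabla\bar y_k)=(\adj\nabla z_k)\xi .
\]
Then $q_k:=\nabla(\bar u_k\cdot\xi)\cdot\sigma_k=\delta_k^{-1}q_\xi(\nabla\bar y_k)$. By Lemma \ref{lem:alg}, $q_k$ is bounded in $L^2$ uniformly in $\xi$, and $q_k-\xi\cdot\gamma_k\xi\to0$ in $L^1$. Hence
\begin{equation}\label{eq:q}
q_k\rightharpoonup\xi\cdot S\xi\quad\text{in } L^2 .
\end{equation}
For $t\in[0,1]$ let $g=\exp(\mathrm it\,\bar u_k\cdot\xi)$, so that $|\nabla g\cdot\sigma_k|\le|q_k|$. Extend $z_k$ and $g$ by zero to a ball containing $\overline\Omega$, which adds only $\partial\Omega$ to the jump sets. Lemma \ref{lem:piola}(ii), applied to the real and imaginary parts of $g$, gives
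\begin{equation}\label{eq:push}
|D_\xi(z_k)_\#g|(\R^d)\le C\qquad\text{uniformly in } k,\ \xi,\ t .
\end{equation}

First take $t=0$. The functions $n_k=(z_k)_\#1$ are bounded in $BV(\R^d)$ and supported in a fixed ball. By \eqref{eq:area} they converge to $\chi_\Omega$ as distributions, and therefore in $L^1$. Let $N_k$ count the preimages in $\Omega$ under $z_k$. Then $N_k\ge n_k$ and $\int(N_k-n_k)=\int_\Omega(|\det\nabla z_k|-\det\nabla z_k)\to0$. So $N_k\to\chi_\Omega$ in $L^1(\R^d)$ as well. Both functions are integer valued, and thus
\[
V_k=\{p\in\Omega:N_k(p)=n_k(p)=1\}\qquad\text{satisfies}\qquad|\Omega\setminus V_k|\to0 .
\]
Put $w_k=\chi_{V_k}(z_k)_\#\bar u_k$. For $p\in V_k$, $w_k(p)$ is the value of $\bar u_k$ at the unique preimage of $p$, and $(z_k)_\#g(p)=\exp(\mathrm it\,w_k(p)\cdot\xi)$. For $h=|h|\xi$, \eqref{eq:push} therefore gives
\[
\int_{V_k\cap(V_k-h)}\big|\exp\big(\mathrm it\,(w_k(p+h)-w_k(p))\cdot\xi\big)-1\big|\,dp\le C|h| .
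\]
Integrate over $t$ and use $\int_0^1|\exp(\mathrm its)-1|\,dt\ge c\langle s\rangle$. This proves \eqref{eq:FK} with $\omega_k=2|\Omega\setminus V_k|$. Let $\bar\cP=(\bar P_j)_j$, $a^k_j$ and $v$ be given by Lemma \ref{lem:FK}.

\emph{Step III: return to the reference configuration.} By \eqref{eq:area}, uniformly in Borel sets $Z\subset\R^d$,
\[
|z_k^{-1}(Z)|\le\int_ZN_k+\|1-|\det\nabla z_k|\|_{L^1(\Omega)}=|Z\cap\Omega|+o(1).
\]
In particular, outside a set of vanishing measure we have $z_k\in V_k$ and hence $w_k\circ z_k=\bar u_k$. The estimate also shows that $f_k\circ z_k\to f$ in measure whenever $f_k\to f$ in measure on $\Omega$, with values in $\R^d\cup\{\infty\}$. Indeed, the distance between $f_k\circ z_k$ and $f\circ z_k$ tends to zero in measure. By Lusin's theorem $f$ is uniformly continuous on a compact set of nearly full measure. This set contains both $x$ and $z_k(x)$ for most $x$, and $z_k\to\id$ in measure.

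We apply this to $f_k=w_k-a^k_j$. Along a subsequence, for every $j$,
\begin{equation}\label{eq:vjk}
v^k_j:=\bar u_k-a^k_j\circ z_k\ \longrightarrow\ \begin{cases}v&\text{a.e.\ in }\bar P_j,\\ \infty&\text{a.e.\ in }\Omega\setminus\bar P_j .\end{cases}
\end{equation}
Since $\delta_k\bar u_k\to0$, it follows that $\delta_ka^k_j\circ z_k\to0$ in measure on $\bar P_j$. Hence the coefficients of $\delta_ka^k_j$ tend to zero: otherwise normalization would produce a nonzero affine map vanishing on $\bar P_j$. Write $\delta_ka^k_j(p)=2Ap+b$, where the skew matrix $A$ and the vector $b$ depend on $j$ and $k$. Then
\[
\delta_kv^k_j=(\Id-A)(\bar y_k-\bar T^k_j),\qquad\text{where }\ \bar T^k_j(x)=(\Id-A)^{-1}\big((\Id+A)x+b\big).
\]
The Cayley transform $(\Id-A)^{-1}(\Id+A)$ is a rotation. So $\bar T^k_j$ is a rigid motion, $\bar T^k_j\to\id$, and
\begin{equation}\label{eq:barT}
\delta_k^{-1}(\bar y_k-\bar T^k_j)\ \text{ has the same limit as } v^k_j \text{ in \eqref{eq:vjk}.}
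\end{equation}
\end{proof}

It remains to identify the limit and to estimate the energies.

\begin{proof}[Proof of Theorem \ref{th:comp}, part 2]
\emph{Step IV: the basic inequality.} We show that for all $\xi\in S^{d-1}$ and all $\tau_j\in\mathcal T$ with $\sup_j\|\tau_j'\|_\infty<\infty$,
\begin{equation}\label{eq:master}
\Big|\int_\Omega\sum\nolimits_j\chi_{\bar P_j}\Big(\tau_j(v\cdot\xi)\,\partial_\xi\phi+\tau_j'(v\cdot\xi)\,(\xi\cdot S\xi)\,\phi\Big)\Big|\le\int_\Omega|\phi|\,d\mu,\qquad\phi\in C^1_c(\Omega).
\end{equation}
By \eqref{eq:vjk}, $|v^k_j(x)\cdot\xi|\to\infty$ in measure on $(\Omega\setminus\bar P_j)\times S^{d-1}$. So along a subsequence, for a.e.\ $\xi$ and all $j$, this convergence holds for a.e.\ $x\notin\bar P_j$. By dominated convergence it suffices to prove \eqref{eq:master} for such $\xi$, and for compactly supported $\tau_j$ of which only finitely many are nonzero. Put
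\[
g_k=\tfrac12-\prod\nolimits_j\big(1-\tau_j(v^k_j\cdot\xi)\big).
\]
Then $|g_k|\le\frac12$ and $J_{g_k}\subset J_{\bar y_k}$. Also $\delta_k|\nabla g_k|\le C$, because $\delta_ka^k_j\to0$. As $\nabla z_k\,\sigma_k$ is a multiple of $\xi$ and $\nabla a^k_j$ is skew, we have $\nabla(v^k_j\cdot\xi)\cdot\sigma_k=q_k$ for every $j$. Hence $\nabla g_k\cdot\sigma_k=\vartheta_kq_k$, where boundedly and almost everywhere
\[
\vartheta_k=\sum_j\tau_j'(v^k_j\cdot\xi)\prod_{i\ne j}\big(1-\tau_i(v^k_i\cdot\xi)\big)\to\sum_j\chi_{\bar P_j}\tau_j'(v\cdot\xi),\qquad g_k\to\sum_j\chi_{\bar P_j}\tau_j(v\cdot\xi)-\tfrac12 .
\]
Let $\phi_k=\phi*\psi_{\delta_k}$. Since $\phi_k\to\phi$ in $C^1$, $\sigma_k\to\xi$ in $L^2$ and \eqref{eq:q} holds, the integral
\[
\int_\Omega\nabla(\phi_kg_k)\cdot\sigma_k=\int_\Omega g_k\nabla\phi_k\cdot\sigma_k+\phi_k\vartheta_kq_k
\]
converges to the integral on the left of \eqref{eq:master}. Lemma \ref{lem:sharp}, applied to $\bar y_k$ and $g_k$, now gives \eqref{eq:master}.

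\emph{Step V: the limit.} In \eqref{eq:master} take $\tau_j\equiv1$ for one index $j$ and zero for the others. This gives $|D_\xi\chi_{\bar P_j}|\le\mu$ for all $\xi$. So $\bar P_j$ has finite perimeter and $\Hd\lfloor(\Omega\cap\partial^*\bar P_j)\le\mu$. A set of finite perimeter has density $\frac12$ at $\Hd$-a.e.\ point of its essential boundary, and at a given point at most two disjoint sets can have this density. Hence the perimeters in $\Omega$ add up to at most $2\mu(\Omega)$, and $\bar\cP$ is a Caccioppoli partition. Next take all $\tau_j$ equal and apply Lemma \ref{lem:chain}. Altogether,
\begin{equation}\label{eq:lim}
v\in GSBD^2(\Omega),\qquad e(\nabla v)=S,\qquad\Hd\lfloor\Gamma\le\mu\quad\text{for }\ \Gamma=J_v\cup\partial\bar\cP .
\end{equation}

\emph{Step VI: conclusion.} Let $\cP$ consist of the sets $\Omega_i\cap\bar P_j$ of positive measure, and let $u=\nabla Tv$. Then $(u,\cP,T)\in\mathcal D_\infty$. To the component $\Omega_i\cap\bar P_j$ we assign the rigid motions $L_i\circ\bar T^k_j$, which converge to $L_i$. By \eqref{eq:barT}, $\delta_k^{-1}(y_k-L_i\circ\bar T^k_j)\to u$ a.e.\ on this component. Property \eqref{eq:sep} holds for two components with different $i$ because the $L_i$ are distinct. For equal $i$ and different $j$ it follows from \eqref{eq:barT}.

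Since $J_u\cup\partial\cP\subset J_T\cup\Gamma$, \eqref{eq:mu} and \eqref{eq:lim} give
\[
\Hd(J_u\cup\partial\cP)\le\Hd(J_T)+\Hd(\Gamma\setminus J_T)\le\mu_0(J_T)+\mu_0(\Gamma\setminus J_T)\le\liminf_{k\to\infty}\Hd(J_{y_k}),
\]
which is \eqref{eq:c4}.

For the elastic energy we argue as in \cite{FJM}. By the polar decomposition, $W(F)=\frac12Q(\gamma(F))+O(\dist^3(F,SO(d)))$ near $SO(d)$. Let $\chi_k$ be the indicator function of $\{\dist(\nabla y_k,SO(d))\le\delta_k^{1/2}\}$. Then $\chi_k\to1$ in measure, so $\chi_k\gamma_k\rightharpoonup S=e(\nabla v)$ in $L^2$, and
\[
\frac1{\eps_k}\int_\Omega W(\nabla y_k)\ge\int_\Omega\frac12Q(\chi_k\gamma_k)-C\delta_k^{1/2}.
\]
Convexity of $Q$ yields \eqref{eq:el}, and Lemma \ref{lem:rep} completes the proof.
\end{proof}

\section{Admissible and coarsest partitions}\label{sec:coarse}

The partition just constructed satisfies \eqref{eq:sep}, so no maximality argument is needed to find the coarsest one.

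\begin{proof}[Proof of Theorem \ref{th:coarse}]
Let $T^k_j$ be the rigid motion of $T_k$ on $P_j$. Suppose that $y_k\to(u',\cP',T')$ by means of maps $T_k'$, made up of rigid motions $L^k_i$. By \eqref{eq:c1} and \eqref{eq:c3}, $\delta_k^{-1}(T_k-T_k')\to u'-u$ a.e. In particular $T'=T$. If $|P_i'\cap P_j|>0$, then by \eqref{eq:c2} the affine maps $\delta_k^{-1}(T^k_j-L^k_i)$ converge in measure on this set, so their coefficients converge. The linear part of the limit is tangent to $SO(d)$ at the value $R_j$ of $\nabla T$ on $P_j$. So the limit has the form $R_j(Ax+b)$ with $A$ skew.

By \eqref{eq:sep}, each $P_i'$ therefore meets only one $P_j$ in positive measure. Thus $\cP'$ refines $\cP$, and $u'-u\in\nabla T\mathcal A(\cP')$. Moreover, $\delta_k^{-1}(L^k_i-L^k_{i'})$ is bounded if $P_i'$ and $P_{i'}'$ lie in the same component of $\cP$, and diverges otherwise. Hence $T_k'$ satisfies \eqref{eq:sep} exactly when $\cP'=\cP$. This shows that $\cP$ is the unique coarsest partition.

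Conversely, let $a=\sum_j(A_jx+b_j)\chi_{P_j}\in\mathcal A(\cP)$. The slices of $a\cdot\xi$ in direction $\xi$ are piecewise constant, so $a\in GSBD^2(\Omega)$ with $e(\nabla a)=0$ and $J_a\subset\partial\cP$. Adding $\nabla Ta$ to $u$ therefore affects neither \eqref{eq:c4} nor \eqref{eq:el}. Lemma \ref{lem:rep}, applied with the rigid motions $x\mapsto T^k_j(\exp(-\delta_kA_j)x-\delta_kb_j)$, gives $y_k\to(u+\nabla Ta,\cP,T)$.
\end{proof}

\section{The effective linearized Griffith model}\label{sec:gamma}

With compactness in hand, the $\Gamma$-limit is obtained essentially as in \cite{F17}.

\begin{proof}[Proof of Theorem \ref{th:gamma}]
(i) By \eqref{eq:c4a}, \eqref{eq:c1} and \eqref{eq:taylor},
\[
\frac1{\eps_k}\int_\Omega W(\nabla y_k)\ge\int_\Omega\frac12Q(e(\nabla T_k^T\nabla u_k))-o(1).
\]
The claim follows from \eqref{eq:c3}, the convexity of $Q$ and \eqref{eq:c4}.

(ii) Approximate $v=\nabla T^Tu$ by $v_n$ as in Theorem \ref{th:dens}, with $v_n\to v$ a.e. Let $n(k)\to\infty$ so slowly that $\|v_{n(k)}\|_\infty+\|\nabla v_{n(k)}\|_\infty\le c\eps_k^{-1/8}$. With $\beta=\sum_j2^{-j}\chi_{P_j}\mathbf e_1$ and $t_k\in(0,\eps_k)$, put
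\[
y_k=T+\delta_k\nabla T\,v_{n(k)}+t_k\beta .
\]
Then $y_k\in SBV_M(\Omega)$ for large $k$; for the remaining $k$ take $y_k=T$. Since $\beta$ jumps $\Hd$-a.e.\ on $\partial\cP$, the parts of $\partial\cP$ on which $y_k$ does not jump are essentially disjoint for different values of $t_k$. So we can choose $t_k$ such that $J_{y_k}=J_{v_{n(k)}}\cup\partial\cP$. It follows that
\[
\Hd(J_{y_k})\to\Hd(J_v\cup\partial\cP)=\Hd(J_u\setminus\partial\cP)+\Hd(\partial\cP).
\]
By frame indifference and \eqref{eq:taylor},
\[
\frac1{\eps_k}\int_\Omega W(\nabla y_k)=\frac1{\eps_k}\int_\Omega W(\Id+\delta_k\nabla v_{n(k)})\to\int_\Omega\frac12Q(e(\nabla v)).
\]
Hence $E_{\eps_k}(y_k)\to E(u,\cP,T)$. Finally $\delta_k^{-1}(y_k-T)\to u$ a.e., so $y_k\to(u,\cP,T)$ by Lemma \ref{lem:rep}.
\end{proof}

\end{document}
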